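# Optimal edge correlations and the sandwich theorem for random regular hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, how much prescribing edges and non-edges of given maximum degrees can change an edge probability in a random $d$-regular $r$-uniform hypergraph. The result holds for every $d$. It improves both the range and the error term of the correlation theorem of Espuny Díaz, Joos, Kühn and Osthus. We then prove the Kim–Vu sandwich theorem for every uniformity $r\ge2$ and every $d$, with a gap of optimal order between the two binomial densities.

## 1. Introduction

Fix $r\ge 2$. An $r$-graph is a subset of $K=\binom{[n]}r$, and $\Delta(\cdot)$ denotes maximum vertex degree. Put
$$N=\binom{n-1}{r-1},\qquad Q=|K|=nN/r .$$
Throughout, $1\le d\le N-1$, $r\mid nd$, and $G=G_{n,d}$ is a uniformly random $d$-regular $r$-graph. It has $M=nd/r$ edges and density $p=d/N=M/Q$.

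We write $\mathbb G(q)$ for the binomial random $r$-graph, with $q$ truncated to $[0,1]$. For disjoint $H,H'\subseteq K$, let $\mathcal E(H,H')$ be the event that $H\subseteq G$ and $H'\cap G=\varnothing$. Probability conditioned on this event is denoted by $\mathbb P_{H,H'}$.

### Previous results

**Edge correlations.** Extending work of Kim, Sudakov and Vu [18], Espuny Díaz, Joos, Kühn and Osthus [5, Corollary 2.3] proved the following. If $d\to\infty$, $d=o(N)$ and $\Delta(H),\Delta(H')=o(d)$, then for $e\notin H\cup H'$,
$$\mathbb P_{H,H'}(e\in G)=p\left(1+O\Big(\frac1n+\frac1d+p+\frac{\Delta(H)}d+\frac{\Delta(H')}d\Big)\right).\tag{1}$$

For $r\ge3$, later enumeration results either allow forbidden edges in a much sparser range [1], or cover larger degrees without forbidden edges [12, 16]. For graphs there are estimates that track individual degrees, both when $d+\Delta(H')=o(n)$ [11, 20, 23] and in dense ranges [13, 24]. In their own ranges, these formulae can be finer than any bound in terms of maximum degrees.

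**Sandwiching.** Kim and Vu [17] conjectured that for $r=2$ and $d\gg\log n$, one can couple $G$ so that with high probability it lies between two binomial random graphs of density $(1+o(1))p$. After work of Gao, Isaev and McKay [8, 9] and of Klimošová, Reiher, Ruciński and Šileikis [19], this was proved by Behague, Il'kovič and Montgomery [2]. They obtain densities $(1\pm\varepsilon)p$ for fixed $\varepsilon$ and $d\ge C(\varepsilon)\log n$, and they ask which functions $\varepsilon(n)$ are possible. Gao, Isaev and Pérez-Giménez [10] give an upper embedding for graphs with $d=O(\log n)$.

For $r\ge3$, Dudek, Frieze, Ruciński and Šileikis [4] proved the lower embedding, with relative error $O((p+\log n/d)^{1/3}+1/n)$. I know of no earlier upper embedding at the asymptotically correct density for $r\ge3$ and $p\le1/2$.

### New results

**Theorem 1.** *For each $r\ge2$ there are $c,C>0$ such that the following holds for all large $n$ and all $d$. Let $H,H'$ be disjoint $r$-graphs with $\Delta(H)\le cd$ and $\Delta(H')\le c(N-d)$. Then $\mathcal E(H,H')$ has positive probability, and every $e\notin H\cup H'$ satisfies*
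$$\big|\mathbb P_{H,H'}(e\in G)-p\big|\le Cp(1-p)\left(\frac{\Delta(H)}d+\frac{\Delta(H')}{N-d}\right).$$

Compared with (1), both restrictions on $d$ and the first three error terms disappear. Forbidden edges are now measured against $N-d$ instead of $d$.

**Theorem 2.** *For each $r\ge2$ and $A>0$ there is $C$ such that the following holds for all large $n$ and all $d$. Put*
$$\theta=\frac CN\Big(\sqrt{\min\{d,N-d\}\log n}+\log n\Big).$$
*There is a coupling of $G$ with $W_-\sim\mathbb G(p-\theta)$ and $W_+\sim\mathbb G(p+\theta)$ such that*
$$\mathbb P(W_-\subseteq G\subseteq W_+)\ge1-n^{-A}.$$

In particular, the Kim–Vu statement holds in every uniformity, with relative error $O(\sqrt{\log n/d})$ for $d\ge\log n$. For graphs, this answers the question of [2] up to a constant factor. We do not determine the best constant, nor prove the hitting-time conjecture of [2].

### Sharpness

Let $H$ consist of $h\le cd$ edges through a vertex $v$, and let $H'=\varnothing$. The average conditional probability of the other $r$-sets through $v$ is
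$$\frac{d-h}{N-h}=p-\frac{(1-p)h}{N-h}.$$
If instead we forbid $h\le c(N-d)$ edges through $v$, the average is $p+ph/(N-h)$. So both terms in Theorem 1 have optimal order.

For Theorem 2, assume $p\le1/2$ by complementation. If $C$ is replaced by a sufficiently small constant, standard binomial estimates show that each vertex of $\mathbb G(p+\theta)$ has degree less than $d$ with probability at least $n^{-1/2}$. Each edge affects $r$ degrees, so Finner's inequality [6] gives
$$\mathbb P(\text{all degrees are at least }d)\le\prod_v\mathbb P(\deg v\ge d)^{1/r}\le\exp(-\sqrt n/r).$$
Thus the order of $\theta$ is optimal for every $d$.

### Methods and conventions

Theorem 1 comes from resampling the links of two vertices. This is related to Cook's shuffling [3] and to the degree switchings of [16, 22].

For Theorem 2 we expose most edges in random order, as in [4, 17], and cover the remainder separately, as in [9]. As in [2], we need to control only typical completions of the exposed graph. We cover the remainder using a coupling form of the spread theorem of Frankston, Kahn, Narayanan and Park [7]. For small $d$ this alone loses a logarithm. We avoid that loss by first reducing the remainder to bounded degree.

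Both theorems are invariant under complementation, so **we assume $p\le1/2$ from now on**. We always take $n$ large. Implicit constants depend only on $r$, and in Section 5 also on $A$. We write $S+a$ for $S\cup\{a\}$, and $\mathrm e$ for Euler's number.

We use the Bernstein and bounded-differences inequalities. We also use Chernoff's bound [14, Theorems 2.1 and 2.10]: if $X$ is binomial or hypergeometric, $\mathbb EX\le\mu$ and $0\le t\le\mu$, then
$$\mathbb P(|X-\mathbb EX|\ge t)\le2\exp\big(-t^2/(3\mu)\big).$$
Couplings with a common marginal are glued by sampling from conditional distributions.

## 2. Shuffling and switching

For distinct vertices $a,b$, an *$ab$-pair* is a set $\{S+a,S+b\}$, where $S$ is an $(r-1)$-subset of $[n]\setminus\{a,b\}$. Its members are *partners*. For fixed $a,b$, these pairs are disjoint. Two $r$-sets are *adjacent* if they form an $ab$-pair for some $a,b$.

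A pair is *split* in an $r$-graph if exactly one of its members is an edge. It *points to $a$* if that member is $S+a$. The number of split $ab$-pairs pointing to $a$, minus the number pointing to $b$, equals $\deg a-\deg b$. In $G$ the two numbers are therefore equal. We denote their common value by $y_{ab}$.

**Lemma 3.** *There are at least $\binom QM(N+1)^{-n}$ $d$-regular $r$-graphs on $[n]$.*

*Proof.* Consider a degree sequence with $\deg a\ge\deg b+2$. Fix everything about an $r$-graph with these degrees except the directions of its split $ab$-pairs. If $x_a$ and $x_b$ of them point to $a$ and $b$, then $x_a\ge x_b+2$. Hence
$$\binom{x_a+x_b}{x_a}\le\binom{x_a+x_b}{x_a-1}.$$
So moving one unit of degree from $a$ to $b$ does not decrease the number of realisations. The constant sequence therefore has the most realisations among the at most $(N+1)^n$ degree sequences with sum $nd$. ∎

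Let $\mathcal P$ be a fixed family of $ab$-pairs, none of which has a member in $H\cup H'$. To *shuffle $\mathcal P$* means to condition on $\mathcal E(H,H')$, on which pairs of $\mathcal P$ are split, and on the status of every $r$-set outside these split pairs. Let $x_a,x_b$ count the split pairs of $\mathcal P$ pointing to $a,b$.

**Lemma 4.** *After shuffling $\mathcal P$, the numbers $x_a,x_b$ are determined, and the pairs pointing to $a$ form a uniform $x_a$-subset of the split pairs of $\mathcal P$. Consequently, if $\{e,f\}\in\mathcal P$ and $a\in e$, then*
$$\mathbb P_{H,H'}(e\in G)-\mathbb P_{H,H'}(f\in G)=\mathbb E_{H,H'}\left[\mathbf 1_{\{e,f\}\text{ split}}\ \frac{x_a-x_b}{x_a+x_b}\right].\tag{2}$$

*Proof.* Redirecting these pairs changes only the degrees of $a$ and $b$, and does not affect $H\cup H'$. Thus the compatible regular $r$-graphs are exactly those with the correct number of pairs pointing to $a$. A given split pair points to $a$ with conditional probability $x_a/(x_a+x_b)$, which gives (2). ∎

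The next bound uses the standard switching of [4, 5, 16].

**Lemma 5.** *There is $C_1=C_1(r)$ with the following property. Let $R$ be uniform in a nonempty family consisting of all $r$-graphs that have prescribed degrees $k_v\le D$ and are disjoint from a given $r$-graph $F$. Let $m=|R|$. If $D\ge1$ and $(m/D)^{r-1}\ge C_1(D+\Delta(F))$, then for every $e\in K$,*
$$\mathbb P(e\in R)\le C_1m^{1-r}\prod_{v\in e}k_v.$$

*Proof.* Fix an ordering of $e$, and suppose $e\in R$. There are $(r!\,m)^{r-1}$ arrays of size $r\times r$ whose first row is $e$ and whose other rows are ordered edges of $R$. Of these, $O(Dm^{r-2})$ have a repeated entry.

The number with a column in $R\cup F$ is $O((D+\Delta(F))D^{r-1})$. To see this, choose that column, which meets $e$, and then choose the rows through its entries. For large $C_1$, at least $m^{r-1}$ arrays remain.

For each remaining array, replacing its rows by its columns gives another member of the family. Each member arises in at most $\prod_{v\in e}\big((r-1)!\,k_v\big)$ ways. Double counting proves the bound. ∎

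## 3. Proof of Theorem 1

Let $p_0=p_0(r)>0$ be sufficiently small, and put $C_2=C_1(2r)^{r-1}$. Apply Lemma 5 to $G\setminus H$, with $D=d$ and $F=H\cup H'$. Whenever the conditioning event has positive probability, we get
$$\mathbb P_{H,H'}(e\in G)\le C_2p\quad\text{if }\ p\le p_0,\ \ |H|\le M/2,\ \ \Delta(H')\le p_0N,\ \ e\notin H.\tag{3}$$

Put $\beta=1/(12r)$ and $c_0=\beta p_0/10$. Call a disjoint pair $(H,H')$ *$j$-small* if deleting at most $j$ edges in total leaves $\Delta(H)\le c_0d$ and $\Delta(H')\le c_0N$.

**Lemma 6.** *There is $\gamma=\gamma(r)>0$ such that the following hold whenever $(H,H')$ is $(r+2)$-small and $\mathbb P(\mathcal E(H,H'))>0$.*

1. *$\mathbb P_{H,H'}(e\in G)=O(p)$ for every $e\notin H$.*
2. *$\mathbb P_{H,H'}(y_{ab}\le\gamma d)=O(\mathrm e^{-\gamma d})$ for all $a\ne b$.*

*Proof.* Part 1 follows from (3) if $p\le p_0$, and is trivial otherwise. For part 2 we may assume that $d$ exceeds a large constant, so that $\Delta(H)\le d/8$.

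*Case $p\le p_0$.* Suppose $y_{ab}\le d/4$, and put $j=\lceil d/4\rceil$. At most $d/4$ edges at $a$ lie in $H$ or have a partner in $H$. Hence $G\setminus H$ contains either $j$ edges through both $a$ and $b$, or both members of $j$ different $ab$-pairs.

At most $rN/n$ members of $K$ contain both $a$ and $b$. Repeated use of (3) and a union bound show that the probability is at most
$$(4\mathrm eC_2r/n)^j+(4\mathrm eC_2^2p)^j\le2\mathrm e^{-j}.$$

*Case $p>p_0$.* We first show that every $d$-regular $G$ satisfies
$$\max_{z\ne a}y_{az}\ge\beta d.\tag{4}$$
For permutations $\psi$ of $[n]$, the function $|G\triangle\psi G|$ is subadditive under composition. Its value at the transposition $(a\,z)$ is $4y_{az}$. Every permutation is a product of at most $3n$ such transpositions. Finally, its average over all permutations is $2(1-p)M\ge nd/r$. This proves (4).

Take $\gamma\le\beta/8$ so small that $(\mathrm e/\gamma)^{2\gamma}\le2^{\beta/4}$. If $y_{ab}\le\gamma d$, then (4) gives some $z\notin\{a,b\}$ with $y_{az}\ge\beta d$.

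Fix $z\notin\{a,b\}$. Let $\mathcal P$ consist of the $az$-pairs whose members avoid $b$ and lie outside $H\cup H'$. The number of excluded pairs is at most
$$2\Delta(H)+2\Delta(H')+rN/n\le\beta d/2.$$
Shuffle $\mathcal P$. This determines $y_{az}$; suppose that $y_{az}\ge\beta d$. Then $x_a,x_z\ge\beta d/2$.

Let $\mathcal S$ be the family of $(r-1)$-sets indexing the split pairs of $\mathcal P$, so $|\mathcal S|\le2d$. Put
$$X=\{S\in\mathcal S:S+a\in G\},\qquad Y=\{S\in\mathcal S:S+b\in G\}.$$
The set $Y$ is determined, while $X$ is uniform among $\binom{x_a+x_z}{x_a}\ge2^{\beta d/2}$ possibilities.

Each member of $X\triangle Y$ gives a split $ab$-pair. Thus $y_{ab}\le\gamma d$ forces $|X\triangle Y|\le2\gamma d$. This leaves at most $(\mathrm e/\gamma)^{2\gamma d}\le2^{\beta d/4}$ possibilities for $X$. Summing over $z$, and using $d\ge p_0(n-1)$, we obtain the bound $n2^{-\beta d/4}=O(\mathrm e^{-\gamma d})$. ∎

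Write $\eta(H,H')=\Delta(H)/d+\Delta(H')/N$. For $s,t\ge0$, let $\phi(s,t)=|s-t|/(s+t)$, with $\phi(0,0)=0$. This is a metric, since $\phi(s,t)=\tanh(\frac12|\log(s/t)|)$ and $\phi(0,t)=1$ for $s,t>0$.

**Lemma 7.** *Let $(H,H')$ be $(r-1)$-small, and let $e,f\notin H\cup H'$ be adjacent. Put $\mathcal E_1=\mathcal E(H+e,H'+f)$ and $\mathcal E_2=\mathcal E(H+f,H'+e)$. Then*
$$\phi\big(\mathbb P(\mathcal E_1),\mathbb P(\mathcal E_2)\big)=O(\eta(H,H')).$$

*Proof.* We may assume $\mathbb P(\mathcal E_1\cup\mathcal E_2)>0$. Let $\{e,f\}$ be an $ab$-pair, and let $\mathcal P$ consist of all $ab$-pairs with no member in $H\cup H'$. Write $y=y_{ab}$. Let $u=2y-x_a-x_b$ be the number of split $ab$-pairs outside $\mathcal P$.

On $\mathcal E_1\cup\mathcal E_2$ we have $1\le\max(x_a,x_b)\le y$, so
$$\frac{|x_a-x_b|}{x_a+x_b}\le1-\frac{\min(x_a,x_b)}{y}\le\frac uy.$$
By (2), it suffices to bound $\mathbb E[u/y\mid\mathcal E_i]$ for each $\mathcal E_i$ of positive probability.

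Let $U$ be the set of $r$-sets outside $H\cup H'$ whose partner lies in $H'$. Then $|U|\le2\Delta(H')$ and $u\le2\Delta(H)+|G\cap U|$. For $g\in U$, Lemma 6 and the bound $y\ge1$ give
$$\mathbb P(g\in G\mid\mathcal E_i)=O(p),\quad\mathbb E[1/y\mid\mathcal E_i]=O(1/d),\quad\mathbb E[1/y\mid\mathcal E_i,\,g\in G]=O(1/d),$$
where the last estimate is needed only if its conditioning is possible. Therefore
$$\mathbb E[u/y\mid\mathcal E_i]=O\big(\Delta(H)/d+p\Delta(H')/d\big)=O(\eta(H,H')).\qquad∎$$

*Proof of Theorem 1.* First let $(H,H')$ be $0$-small, with $\mathbb P(\mathcal E(H,H'))>0$, and put $\eta=\eta(H,H')$. We show that
$$\mathbb P_{H,H'}(e\in G)=p(1+O(\eta))\qquad(e\notin H\cup H').\tag{5}$$
If $\eta=0$, this follows from symmetry. Otherwise $\eta\ge1/N$.

Take distinct $e,f\notin H\cup H'$. Join them by a path $\Pi$ of at most $r+1$ consecutively adjacent $r$-sets. The path may meet $H\cup H'$. For $I\subseteq\Pi$, put
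$$w(I)=\mathbb P\big(\mathcal E(H\setminus\Pi,H'\setminus\Pi)\text{ and }G\cap\Pi=I\big).$$
Suppose $e\in I$ and $f\notin I$, and let $I'=I-e+f$. One can turn $I$ into $I'$ by at most $2r-1$ exchanges of the statuses of consecutive members of $\Pi$. Each nontrivial exchange is covered by Lemma 7, with the other members of $\Pi$ added to the conditioning. Exactly $|I|-1$ of those members are required to be present. The triangle inequality gives
$$\phi(w(I),w(I'))=O\big(\eta+(|I|-1)/d\big).\tag{6}$$

Now suppose also that $H\cap\Pi\subseteq I$ and $H'\cap I=\varnothing$. Put $i=|I\setminus H|\ge1$. Part 1 of Lemma 6 gives
$$w(I)+w(I')=O(p^i)\,\mathbb P(\mathcal E(H,H')).$$
Also $|I|-1\le i-1+r\Delta(H)$. Since $p/d=1/N\le\eta$, (6) yields
$$\frac{|w(I)-w(I')|}{\mathbb P(\mathcal E(H,H'))}=O\Big(p^i\Big(\eta+\frac{i-1}d\Big)\Big)=O(p\eta).$$
Summing over these $I$ shows that $\mathbb P_{H,H'}(e\in G)-\mathbb P_{H,H'}(f\in G)=O(p\eta)$. The average of $\mathbb P_{H,H'}(f\in G)$ over $f\notin H\cup H'$ is
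$$\frac{M-|H|}{Q-|H|-|H'|}=p(1+O(\eta)).$$
This proves (5).

Choose $c\le c_0$ so small that, under the hypotheses of the theorem, the right side of (5) lies strictly between $0$ and $1$. Imposing the conditions one at a time then shows that $\mathcal E(H,H')$ has positive probability. As $p\le1/2$, (5) is the required estimate. ∎

## 4. Two coupling lemmas

The first lemma is a version of the soft local time construction of Popov and Teixeira [26]. Consider a finite random process that reveals distinct elements $g_1,\dots,g_T$ of $K$, possibly along with other information. The history determines whether another step takes place. Let $\pi_i(e)$ be the conditional probability that $g_i=e$, given the history before step $i$.

**Lemma 8.** *The process can be constructed together with two families $(\xi_e)_{e\in K}$ and $(\tau_i)_{i\ge1}$, each consisting of independent $\mathrm{Exp}(1)$ variables, so that $(\tau_i)$ is independent of the process and*
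$$\{g_1,\dots,g_T\}=\{e:\xi_e\le\ell(e)\},\qquad\text{where }\ \ell(e)=\sum_{i\le T}\tau_i\pi_i(e).$$

*Proof.* Sample the $\xi_e$, and start all the $\ell(e)$ at zero. At step $i$, increase each $\ell(e)$ at speed $\pi_i(e)$ until an unchosen element satisfies $\ell(e)=\xi_e$. Let $g_i$ be that element, and let $\tau_i$ be the elapsed time. Sample any other information from its conditional law, using fresh randomness.

By induction and memorylessness, given the history and the earlier durations, the differences $\xi_e-\ell(e)$ for unchosen $e$ are independent $\mathrm{Exp}(1)$ variables. Hence $g_i$ and $\tau_i$ are conditionally independent, with laws $\pi_i$ and $\mathrm{Exp}(1)$. Sample the $\tau_i$ with $i>T$ independently. ∎

A random set $R\subseteq K$ is *$\rho$-spread* if $\mathbb P(U\subseteq R)\le\rho^{|U|}$ for all $U\subseteq K$. The next lemma is a coupling form of the theorem of [7]. Its proof uses the posterior resampling idea of Mossel, Niles-Weed, Sun and Zadik [25]. See [21] for related couplings.

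**Lemma 9.** *Let $R$ be $\rho$-spread, where $\rho>0$, and let $t\ge1$ be an integer. Then $R$ can be coupled with $W\sim\mathbb G(4t\rho)$ so that $\mathbb P(R\not\subseteq W)\le2^{-t}Q$.*

*Proof.* We may assume $q=4\rho<1$. Let $\nu$ be the law of $R$, and let $\mu$ be the law of $\mathbb G(q)$. Take $W_1\sim\mu$ independent of $R$, and put $Y=R\cup W_1$. Using fresh randomness, sample $R'$ from the conditional law of $R$ given $Y$. Then $R'$ has law $\nu$, and $R'\setminus W_1\subseteq R\cap R'$.

Put $Z(y)=\mathbb P(Y=y)/\mu(y)$. Since
$$\mathbb P(R=s,\,Y=y)=\nu(s)\mu(y)q^{-|s|}\mathbf 1_{s\subseteq y},$$
we have
$$\begin{aligned}
\mathbb E\big[Z(Y)\,2^{-|R|}4^{|R\cap R'|}\big]
&=\sum_{s,s'}\nu(s)\nu(s')\,2^{-|s|}(4/q)^{|s\cap s'|}\\
&\le\sum_s\nu(s)2^{-|s|}\sum_{U\subseteq s}\rho^{-|U|}\,\mathbb P(U\subseteq R)\ \le\ 1.
\end{aligned}$$
The quantity $\mathbb E\log Z(Y)$ is a relative entropy, so it is nonnegative. Jensen's inequality for the logarithm now gives $\mathbb E|R\cap R'|\le\frac12\mathbb E|R|$. Hence $\mathbb E|R'\setminus W_1|\le\frac12\mathbb E|R|$.

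Conditional on any value of $W_1$, the set $R'\setminus W_1$ is still $\rho$-spread. Indeed, it is contained in $R$, which is independent of $W_1$.

We may therefore apply induction on $t$ to this conditional law. This couples $R'$ with independent $W_1,\dots,W_t\sim\mathbb G(q)$ so that
$$\mathbb E\big|R'\setminus(W_1\cup\dots\cup W_t)\big|\le2^{-t}\,\mathbb E|R|.$$
The union is binomial with density at most $tq$. Enlarge it to $W$ and apply Markov's inequality. ∎

## 5. Proof of Theorem 2

Put $B=A+r+1$ and $\sigma=\sqrt{d\log n}+\log n$. Let $L=L(r,A)$ be sufficiently large, and set
$$m=\min\{M,\lceil Ln\log n/r\rceil\},\qquad T=M-m,\qquad k=rm/n.$$
Thus $1\le k\le L\log n+1$. Order the edges of $G$ uniformly at random as $g_1,\dots,g_M$. Put $G_i=\{g_1,\dots,g_i\}$ and $R=G\setminus G_T$.

**Proposition 10.** *For some $\theta_1=O(\sigma/N)$, one can couple $G_T$ with $V_\pm\sim\mathbb G(p\pm\theta_1)$ so that $V_-\subseteq G_T\subseteq V_+$ with probability $1-O(n^{-A-1})$.*

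**Proposition 11.** *For some $\theta_2=O(\sigma/N)$, one can couple $(G_T,R)$ with $W\sim\mathbb G(\theta_2)$ so that $W$ is independent of $G_T$, and $R\subseteq W$ with probability $1-O(n^{-B})$.*

These imply Theorem 2. First sample $(G_T,V_-,V_+)$. Then sample $(R,W)$ from its conditional law given $G_T$. The set $W$ is independent of $V_+$, so $V_+\cup W$ is binomial with density at most $p+\theta_1+\theta_2$. Also
$$V_-\subseteq G\subseteq V_+\cup W$$
with probability at least $1-n^{-A}$. Thinning $V_-$ and enlarging $V_+\cup W$ gives the exact densities in the theorem.

### 5.1. Proof of Proposition 10

If $T=0$, then $d=O(\log n)$ and we may take $\theta_1=p$. So assume $T>0$. For $0\le i\le T$, put
$$k_i=r(M-i)/n\ge L\log n,\qquad\varepsilon_i=\sqrt{\log n/k_i}\le L^{-1/2}.$$

**Step 1: the unexposed split pairs are balanced.** Let $x^i_{ab}$ count the $ab$-pairs with $S+a\in G\setminus G_i$ and $S+b\notin G$. Given $G$, both $x^i_{ab}$ and $x^i_{ba}$ are hypergeometric, with the same mean $y_{ab}k_i/d\le k_i$. Each degree of $G\setminus G_i$ is hypergeometric with mean $k_i$.

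Let $\mathcal A_i$ be the event that $\Delta(G\setminus G_i)\le2k_i$ and, for all $a\ne b$,
$$x^i_{ab}\ge\gamma k_i/2,\qquad|x^i_{ab}-x^i_{ba}|\le C_3\varepsilon_ik_i.$$
Choose $C_3=C_3(r,A)$ large, and then $L$ large. Chernoff's bound and part 2 of Lemma 6, with $H=H'=\varnothing$, give
$$\mathbb P(\mathcal A_i^c)\le n^{-2B}.\tag{7}$$
By Markov's inequality, with probability at least $1-n^{r-B}$ we have $\mathbb P(\mathcal A_i^c\mid G_i)\le n^{-B}$ for all $i<T$.

Given $g_1,\dots,g_i$, the law of $G$ is $\mathbb P_{G_i,\varnothing}$. Write $P_i(e)=\mathbb P_{G_i,\varnothing}(e\in G)$. Apply (2) with $\mathcal P$ the family of $ab$-pairs with no member in $G_i$. On the event just described, all adjacent $e,f\notin G_i$ satisfy
$$|P_i(e)-P_i(f)|\le(C_3/\gamma)\,\varepsilon_i\big(P_i(e)+P_i(f)\big)+n^{-B}.\tag{8}$$

**Step 2: non-edges are joined by short walks.** We claim that, with probability $1-O(n^{-B})$, any two $r$-sets $e,f$ are joined by a walk of at most $2r$ adjacency steps whose interior avoids $G$.

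Choose $\lceil\log^2n\rceil$ pairwise disjoint $r$-sets, all disjoint from $e\cup f$. Walk from $e$ to $f$ through each of them, replacing one vertex at a time. These walks have disjoint interiors.

Expose their interior members one at a time. Each belongs to $G$ with conditional probability at most $2/3$. This follows from (3) when $p\le p_0$, and from Theorem 1 when $p>p_0$. Hence all the walks are blocked with probability at most $(1-3^{-2r})^{\log^2n}$. A union bound over $e,f$ proves the claim.

**Step 3: the next edge is almost uniform.** Suppose the conclusions of Steps 1 and 2 hold. The average of $P_i(e)$ over $e\notin G_i$ is $(M-i)/(Q-i)\ge k_i/N$. Let $P_i^*$ be the maximum over these $e$. Then $\varepsilon_iP_i^*\ge1/N\ge n^{-B}$.

Summing (8) along a walk gives
$$|P_i(e)-P_i(f)|\le C_4\varepsilon_iP_i^*\qquad(e,f\notin G_i),$$
where $C_4=2r(2C_3/\gamma+1)$ does not depend on $L$. For large $L$ we have $C_4\varepsilon_i\le1/2$, so $P_i^*$ is at most twice the average.

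The conditional law of $g_{i+1}$ is $\pi_{i+1}(e)=P_i(e)/(M-i)$ for $e\notin G_i$. Thus, with probability $1-O(n^{-A-1})$,
$$\frac{1-2C_4\varepsilon_i}{Q-i}\le\pi_{i+1}(e)\le\frac{1+2C_4\varepsilon_i}{Q-i}\qquad(i<T,\ e\notin G_i).\tag{9}$$

**Step 4: the coupling.** Apply Lemma 8 to $g_1,\dots,g_T$, and put
$$\ell_\pm=\sum_{i<T}\tau_{i+1}\frac{1\pm2C_4\varepsilon_i}{Q-i}.$$
When (9) holds, $\ell(e)\le\ell_+$ for all $e$, and $\ell(e)\ge\ell_-$ for $e\notin G_T$. Hence
$$\{e:\xi_e\le\ell_-\}\subseteq G_T\subseteq\{e:\xi_e\le\ell_+\}.$$
We have $Q-i\ge Q/2$, and
$$\sum_{i<T}\frac1{Q-i}=-\log(1-p)+O(m/Q),\qquad\sum_{i<T}\varepsilon_i\le\sum_{j=1}^M\sqrt{\frac{n\log n}{rj}}=O\big(n\sqrt{d\log n}\big).$$
So $\mathbb E\ell_\pm=-\log(1-p)+O(\sigma/N)$. The coefficients of the $\tau_i$ are $O(1/Q)$, and Bernstein's inequality for exponential variables gives
$$\mathbb P\big(|\ell_\pm-\mathbb E\ell_\pm|>\sigma/N\big)\le2\exp\big(-\Omega(\min\{n^2\sigma^2/M,\ n\sigma\})\big)\le\mathrm e^{-\Omega(n)}.$$
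The map $x\mapsto1-\mathrm e^{-x}$ is increasing and $1$-Lipschitz on $[0,\infty)$. We may therefore take
$$V_\pm=\{e:1-\exp(-\xi_e)\le p\pm\theta_1\},$$
with $\theta_1$ a large constant multiple of $\sigma/N$. ∎

### 5.2. Proof of Proposition 11 when $d\ge\log^3n$

Here $T>0$ and $k\ge L\log n$. Given $G_T=H$, the remainder $R$ is uniform in the family $\Omega(H)$ of $r$-graphs that are disjoint from $H$ and whose union with $H$ is $d$-regular. Call $R\in\Omega(H)$ *good* if $(H,R)$ satisfies $\mathcal A_T$.

We first show that, with probability at least $1-2^{-m}$,
$$|\Omega(G_T)|\ge\big(Q/(8m)\big)^m.\tag{10}$$
By Lemma 3,
$$\mathbb P(G_T=H)\le\frac{|\Omega(H)|\,(N+1)^n}{\binom QM\binom MT}.$$
There are at most $\binom QT$ possible $H$, and $\binom QM\binom MT=\binom QT\binom{Q-T}m$. So, for large $L$, (10) fails with probability at most
$$\frac{(Q/(8m))^m(N+1)^n}{\binom{Q-T}m}\le4^{-m}(N+1)^n\le2^{-m}.$$

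Fix $H$ satisfying (10). We claim that, for some constant $C_5$ and all $U\subseteq K$,
$$\mathbb P(R\text{ is good and }U\subseteq R\mid G_T=H)\le(C_5m/Q)^{|U|}.\tag{11}$$
We may assume $t=|U|\le m$. Let $\delta=\delta(r)>0$ be small.

**Large sets.** Suppose $t>\delta m$. At most $\binom Q{m-t}\le\mathrm e^m(Q/m)^{m-t}$ members of $\Omega(H)$ contain $U$. By (10), their proportion is at most
$$(8\mathrm e)^m(m/Q)^t\le\big((8\mathrm e)^{1/\delta}m/Q\big)^t.$$

**Small sets.** Suppose $t\le\delta m$. Write $U=\{e_1,\dots,e_t\}$, and fix an ordering of each $e_j$. Starting from a good $R\supseteq U$, we remove $e_1,\dots,e_t$ by successive switchings. Each switching also removes $r$ other edges.

Let $R'\in\Omega(H)$ be the current $r$-graph before the removal of $e_j=\{v_1,\dots,v_r\}$. Call an edge of $R$ *available* if it lies in $R'\setminus U$. At most $(r+1)t$ edges of $R$ are unavailable. Call a vertex *depleted* if it lies in more than $\gamma k/4$ unavailable edges. There are at most $4(r+1)\delta n/\gamma$ depleted vertices.

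Choose an ordered tuple $(u_1,\dots,u_r)$ of non-depleted vertices such that:

- the set $f=\{u_1,\dots,u_r\}$ is not in $H$;
- in $R\cup R'$, the $u_i$ are at distance at least $3$ from each other and from $e_j$.

Since $|H|\le Q/2$ and $\Delta(R\cup R')\le4k$, the number of choices is at least
$$\tfrac12r!\,Q-4r(r+1)\delta n^r/\gamma-O(k^2n^{r-1})\ge n^r/4.$$

For each $i$, choose a $u_iv_i$-pair such that $S_i+u_i$ is available and $S_i+v_i\notin H$. There are at least $\gamma k/4$ choices, because $R$ is good and $u_i$ is not depleted. Now replace
$$e_j,\ S_1+u_1,\dots,S_r+u_r\qquad\text{by}\qquad f,\ S_1+v_1,\dots,S_r+v_r.$$
The distance condition ensures that the removed edges are pairwise disjoint, and that no added edge is already in $R'$. The added edges partition the same vertex set as the removed edges. The result therefore lies in $\Omega(H)$, and it still contains $e_{j+1},\dots,e_t$.

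Given the result of one switching, there are at most $r!\,m(2k)^r$ ways to reverse it: choose the ordered edge $f$ and one edge at each $v_i$. Double counting sequences of $t$ switchings bounds the probability in (11) by
$$\left(\frac{r!\,m(2k)^r}{(n^r/4)(\gamma k/4)^r}\right)^t=\big(O(m/Q)\big)^t.$$
This proves (11).

Let $\widetilde R=R$ if $R$ is good, and $\widetilde R=\varnothing$ otherwise. By (11), given $G_T=H$, the set $\widetilde R$ is $O(\log n/N)$-spread. Apply Lemma 9 with $t=\lceil(B+r)\log_2n\rceil$. This covers $\widetilde R$, with failure probability at most $n^{-B}$, by $W\sim\mathbb G(\theta_2)$, where
$$\theta_2=O(\log^2n/N)=O(\sigma/N).$$
For $H$ violating (10), sample $W$ independently with the same law. Then $W$ is independent of $G_T$. By (7) and (10), the total failure probability is $O(n^{-B})$. ∎

### 5.3. Proof of Proposition 11 when $d<\log^3n$

We cover $R$ using density $O(\log n/N)$. Condition on $G_T=H$, which determines the degrees of $R$. We may assume $\Delta(R)\le2k$. This is automatic if $T=0$, and otherwise it fails with probability at most $n^{-2B}$, by (7). On exceptional histories, here and below, we sample the required binomial $r$-graphs independently.

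**Step 1: reduction to bounded degree.** Let $\kappa=\kappa(r)$ be a large constant, and put $h_j=2^{-j}k$. Let $J\ge0$ be least such that $h_J\le2\kappa$. Then $h_J\ge1$, and $h_j>\kappa$ for $1\le j\le J$.

Start with $R_0=R$. For $1\le j\le J$, obtain $R_j$ from $R_{j-1}$ as follows.

- **(a)** Delete each edge independently with probability $1/2$.
- **(b)** List the vertices whose degree now exceeds $4h_j$, and delete all edges at those vertices.

Thus $\Delta(R_j)\le4h_j$. We claim that, with probability $1-O(n^{-B})$,
$$|R_j|\ge nh_j/(4r)\qquad(0\le j\le J).\tag{12}$$

Fix $R$, and toss all the coins for (a) in advance, $J$ for each edge. Let $R^{(i)}$ consist of the edges whose first $i$ coins say "keep". Call $e\in R^{(j)}$ *safe* if every vertex of $e$ has degree at most $4h_i$ in $R^{(i)}$, for all $1\le i\le j$. Every safe edge belongs to $R_j$.

Given $e\in R^{(j)}$, the degree in $R^{(i)}$ of a vertex of $e$ is one plus a binomial variable of mean at most $2h_i$. Hence, for large $\kappa$, the conditional probability that $e$ is not safe is at most
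$$2r\sum_{i=1}^j\mathrm e^{-h_i/6}\le\frac12.$$
The expected number of safe edges is therefore at least $2^{-j}m/2=nh_j/(2r)$.

Changing the coins of one edge changes the number of safe edges by at most $2rk$. By the bounded-differences inequality, (12) fails for a given $j$ with probability at most $\exp(-\Omega(n/k^3))$. This proves the claim.

**Step 2: covering the deleted edges.** We now regard $R$ as random again, and reveal the deleted edges one at a time.

In (a), first sample the binomial number of deletions. Then delete that many uniformly random edges successively. In (b), treat the listed vertices in order. At each listed vertex $v$, repeatedly delete a uniformly random edge at $v$ until none remains.

At every moment, the history determines the degrees of the current $r$-graph $R'$. The probability of the history is the same for every initial $R$ containing the revealed edges, since it is a product of binomial probabilities and factors $1/|R'|$ or $1/\deg_{R'}(v)$. Hence, given the history, $R'$ is uniform among the $r$-graphs with its degrees that avoid $H$ and the revealed edges. This forbidden $r$-graph has maximum degree at most $d<\log^3n$.

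Along any history satisfying (12), throughout stage $j$ we have
$$\Delta(R')\le8h_j,\qquad|R'|\ge nh_j/(4r).$$
So Lemma 5 applies. In a step of type (a), the next edge has law
$$\pi(e)=\frac{\mathbb P(e\in R'\mid\text{history})}{|R'|}=O(n^{-r}).$$
In a step of type (b) at $v$, its law is supported on $r$-sets through $v$. For these,
$$\pi(e)=\frac{\mathbb P(e\in R'\mid\text{history})}{\deg_{R'}(v)}=O(n^{1-r}),$$
because the factor $\deg_{R'}(v)$ in Lemma 5 cancels.

Apply Lemma 8. There are at most $m=O(n\log n)$ steps of type (a), and at most $2k=O(\log n)$ steps of type (b) at each vertex. The durations $\tau_i$ are independent of the process. A sum of $s$ of them exceeds $2s+2x$ with probability at most $\mathrm e^{-x}$.

Thus, with probability $1-O(n^{-B})$, the steps of type (a) take total time $O(n\log n)$, and the steps of type (b) at each vertex take total time $O(\log n)$. In that case every $e\in K$ satisfies
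$$\ell(e)=O\big(n^{-r}\cdot n\log n+n^{1-r}\log n\big)=O(\log n/N).$$
Let $W'=\{e:\xi_e\le C_6\log n/N\}$, with $C_6$ large. Then $W'$ is binomial with density $O(\log n/N)$, and it contains $R\setminus R_J$ with probability $1-O(n^{-B})$.

**Step 3: covering $R_J$.** Fix a complete history satisfying (12). Then $R_J$ is uniform among the $r$-graphs with prescribed degrees at most $D=8\kappa$ that avoid a fixed $r$-graph of maximum degree at most $d$. It has $m'\ge n/(4r)$ edges.

Let $|U|=t\le m'$, and put $t'=\min\{t,\,m'-\lceil\sqrt n\rceil\}$. Condition successively on $t'$ edges of $U$ belonging to $R_J$. At each step at least $\sqrt n$ edges remain, and the forbidden $r$-graph still has maximum degree at most $d$. Lemma 5 and the inequality $\prod_{i<t'}(m'-i)\ge(m'/\mathrm e)^{t'}$ give
$$\mathbb P(U\subseteq R_J\mid\text{history})\le\prod_{i<t'}\frac{C_1D^r}{(m'-i)^{r-1}}\le(C_7/N)^{t'}$$
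for a constant $C_7\ge1$.

If $t'<t$, then $t\ge n/(5r)$, so $N^{t-t'}\le N^{\lceil\sqrt n\rceil}\le2^t$. Therefore $R_J$ is conditionally $(2C_7/N)$-spread. Lemma 9 covers it, with failure probability at most $n^{-B}$, by a binomial $r$-graph $W''$ of density $O(\log n/N)$. (For a uniform perfect matching, this step is the theorem of Johansson, Kahn and Vu [15].)

Sample $(R_J,W'')$ given the history, using fresh randomness. The conditional law of $W''$ does not depend on the history, and that of $W'$ does not depend on $H$. Thus $G_T$, $W'$ and $W''$ are independent, and $W=W'\cup W''$ has the required properties. This completes the proofs of Proposition 11 and Theorem 2. ∎
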